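# The dimension range in which link concordance implies link homotopy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that link concordance implies link homotopy for link maps of compact polyhedra of dimensions $n_1\ge n_2\ge\cdots$ into an $N$-manifold, provided that $n_1+2n_2\le 3N-6$. This contains the theorem of Borodzik, Powell and Teichner on spherical link maps of codimension at least two. It extends their theorem to arbitrary polyhedra, and it permits one component of codimension one or less.

The range is optimal: for $N\ge3$ the implication holds in general if and only if $n_1+2n_2\le 3N-6$ or $2n_2\le N-2$. In particular it fails for manifolds of codimension one. The proof of the implication uses a dimension count in place of Cerf theory.

# Part 1. Main results and outlines of proofs

## 1.1. Link maps, link homotopy, and link concordance

Let $Y$ be a PL manifold of dimension $N$, for instance a smooth manifold. Let $X=X_1\sqcup\dots\sqcup X_r$, with $r\ge2$, be a compact polyhedron whose *components* $X_i$ have dimensions $n_1\ge\dots\ge n_r$. The $X_i$ need not be connected. A *link map* $X\to Y$ is a continuous map under which the $X_i$ have disjoint images, and a *link homotopy* is a path of link maps. With $I=[0,1]$, a *link concordance* is a link map $X\times I\to Y\times I$ that takes $X\times\{i\}$ into $Y\times\{i\}$ for $i=0,1$. Link homotopies are the level-preserving link concordances.

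That concordance implies link homotopy was shown by Giffen [Gi] and Goldsmith [Go] for classical links, and by Bartels and Teichner [BT] for surfaces in 4-manifolds. Koschorke [Ko] and Habegger and Kaiser [HK] proved it for spheres in certain dimension ranges. Melikhov [Me] proved it for polyhedra with all $n_i\le N-3$. Borodzik, Powell and Teichner [BPT] reached $n_i\le N-2$, for spheres in $S^N$ and for immersed concordances of closed manifolds. Our main theorem goes further in two directions.

**Theorem 1.1.1.** *Suppose that $n_1+2n_2\le 3N-6$, or that $N\ge3$ and $2n_2\le N-2$. Then every link concordance $X\times I\to Y\times I$ is homotopic, through link concordances and rel. ends, to a level-preserving one. In particular, link concordant link maps $X\to Y$ are link homotopic.*

First, the theorem covers all polyhedra of codimension two, including manifolds that do not immerse. Second, if the smaller components have codimension at least $k\ge3$, then $X_1$ may have dimension up to $N+2k-6\ge N$. This enlarges the range of [BPT] even for spheres in $S^N$. The alternative $2n_2\le N-2$ is the range in which the concordances of the smaller components embed by general position. It is included to make the statement sharp.

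**Theorem 1.1.2.** *Let $(N-1)/2\le n\le N-2$ and $q=3N-5-2n$. Put $Y=S^N$ if $2n\ge N$, and $Y=S^1\times S^{N-1}$ if $2n=N-1$. There is a link map $S^q\sqcup S^n\to Y$ that is link concordant to a componentwise constant link map, but not link homotopic to one.*

**Corollary 1.1.3.** *Fix $N\ge3$ and $n_1\ge\dots\ge n_r$. Link concordance implies link homotopy for all link maps from polyhedra of these dimensions to $N$-manifolds if and only if*
$$n_1+2n_2\le 3N-6\qquad\text{or}\qquad 2n_2\le N-2.$$
*The same holds with closed connected manifolds in place of polyhedra.*

For every $N\ge4$, Theorem 1.1.2 gives a counterexample $S^{N-1}\sqcup S^{N-2}\to S^N$. Precomposing with a projection gives one with domain $S^{N-1}\sqcup(S^{N-2}\times S^1)$. So the question on codimension one link maps raised in [BPT, Section 1.2] has a negative answer. The closest earlier example is a link map $S^1\sqcup S^1\sqcup S^2\to S^3$ due to Sayakhova, which we know from the account in [Me, Section 1].

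We do not treat regular homotopy, for which see [BPT, Theorem 1.2.1]. For $N\le 2$ we treat only points in surfaces.

## 1.2. Shadows: an outline of the proof of Theorem 1.1.1

We try to make a component of dimension $q$ level-preserving by sliding its points along the lines of a flow on $Y\times I$. The other components get in the way. We record this in a relation $R$, consisting of the pairs of points that have an obstacle between them. If $\dim R\le 2N-q-1$, then a generic concordance admits no long chains of such pairs, and there is a new height function for which the slides are unobstructed. This is a relative of Zeeman's sunny collapsing [Ze], as used by Hudson [Hu] and Melikhov [Me].

An arbitrary obstacle gives $\dim R\le N+2$, and one of codimension two gives $\dim R\le N+1$. The main issue is to keep level-preserving those components, of dimension at most $n$, that already are so. We choose a flow that follows them except near their self-intersections, and show that they contribute at most $2n-N+5$. The inequality $2n-N+5\le 2N-q-1$ is precisely $q+2n\le3N-6$.

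## 1.3. A guide through the paper

Part 2 develops the straightening procedure. Part 3 constructs the flow and proves Theorem 1.1.1. Part 4 contains the examples and is independent of Parts 2 and 3, apart from the proof of Corollary 1.1.3.

**Assumptions and conventions.** We write $M=Y\times I$, and $t\colon M\to I$ for the height. A *concordance* is a map $G\colon Q\times I\to M$, with $Q$ a compact polyhedron, that takes $Q\times\{i\}$ into $Y\times\{i\}$ for $i=0,1$. Its *tracks* are the paths $s\mapsto G(x,s)$.

A *deformation* is a homotopy through link concordances, during which the ends may move. Sufficiently close link concordances are deformations of each other. For Theorem 1.1.1 it is enough to find a deformation to a level-preserving map, since the link homotopies swept out by the ends can be spliced on as collars.

In Parts 2 and 3 we push the concordance off the boundary of $Y$ and replace $Y$ by a compact neighbourhood of its projection. So $Y$ is compact, and concordances take values in $\operatorname{Int}Y\times I$. A *cube* is a PL embedded Euclidean cube of full dimension, in whose coordinates we compute.

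We regard compact polyhedra as semialgebraic sets and use the following facts [BCR].

- Taking closures preserves dimension.
- If a semialgebraic map $A\to A'$ has fibres of dimension at most $j$, then $\dim A\le\dim A'+j$.
- If $A'$ is a manifold, the fibres over all points outside a nowhere dense set have dimension at most $\dim A-\dim A'$.
- A continuous semialgebraic function on a closed semialgebraic subset of a locally closed semialgebraic set has a continuous semialgebraic extension.

A set of negative dimension is empty.

# Part 2. Straightening along a flow

## 2.1. General position for directed paths

**Lemma 2.1.1 (General Position).** *Let $\mathcal S\subseteq(Q\times(0,1))^m$ be a semialgebraic set of tuples of pairwise distinct points. Let $\mathcal T\subseteq M^m$ be compact and semialgebraic, with $\dim\mathcal S+\dim\mathcal T<m(N+1)$. Then the concordances $G$ for which $G^m(\mathcal S)$ misses $\mathcal T$ form a residual set in the uniform topology.*

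*Proof.* Since $\mathcal S$ is a countable union of compact semialgebraic sets, we may assume it is compact. The condition is then open.

For density, start with a PL concordance $G$ that maps $Q\times(0,1)$ into $\operatorname{Int}M$. Cut $\mathcal S$ into finitely many compact semialgebraic pieces, each lying in a product $Z_1\times\dots\times Z_m$ of disjoint compact sets with $G(Z_i)$ inside a cube. Using PL bump functions with disjoint supports, translate the maps $G|_{Z_i}$ by independent small vectors $w_i\in\mathbb R^{N+1}$. The tuples $(w_i)$ for which the image of the piece meets $\mathcal T$ form a set of dimension at most $\dim\mathcal S+\dim\mathcal T$. So an arbitrarily small perturbation clears one piece, and by openness we can clear them all in turn. ∎

Let $G$ be a concordance and let $R\subseteq M\times M$. On $Q\times I$, draw a *track arrow* $(x,s)\to(x,s')$ whenever $s<s'$, and an *$R$-arrow* $z\to z'$ whenever $(G(z),G(z'))\in R$. Call $G$ *$R$-bounded* if the number of $R$-arrows in a directed path is bounded. Paths are allowed to revisit vertices.

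**Lemma 2.1.2 (Bounded Paths).** *Let $\dim Q\le q$. Let $R$ be a compact transitive relation with $t(a)<t(b)$ for all $(a,b)\in R$. Suppose $R$ lies in a semialgebraic set of dimension at most $2N-q-1$. Then $R$-bounded concordances are dense.*

*Proof.* Consider tuples $(z_1,z_1',\dots,z_\ell,z_\ell')$ of distinct points of $Q\times(0,1)$ with track arrows $z_i\to z_i'$. They form a set of dimension at most $\ell(q+2)$. An $R$-arrow $z_i'\to z_{i+1}$ imposes a condition of codimension at least $q+3$ on the values of $G$. By Lemma 2.1.1 and Baire's theorem, a dense set of $G$ admits

- no such tuple, for any $\ell\ge1$, with $R$-arrows $z_i'\to z_{i+1}$ for all $i\in\mathbb Z/\ell$;
- no such tuple with $\ell=q+4$ and $R$-arrows $z_i'\to z_{i+1}$ for all $i<\ell$.

Fix such a $G$. If a track arrow is preceded and followed by $R$-arrows, then both its ends lie in $Q\times(0,1)$. Arrows of the same kind compose, and there is no arrow $z\to z$. So a shortest directed cycle would alternate between the two kinds and have distinct vertices, which we have excluded. Hence every directed path has distinct vertices.

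Composing consecutive arrows of the same kind makes a directed path alternate, and it then has at most $q+4$ $R$-arrows. Each of these stands for at most $1/\delta$ of the original ones, where $\delta>0$ is the minimum of $t(b)-t(a)$ on $R$. ∎

## 2.2. The Straightening Lemma

We use the following theorem of Levin [Le]. *For a closed preorder $\preceq$ on a compact metric space, there is a continuous real function $\upsilon$ such that $z\preceq z'$ implies $\upsilon(z)\le\upsilon(z')$, with strict inequality unless also $z'\preceq z$.*

**Definition 2.2.1.** A *guide* consists of an isotopy $\psi_t$ of $Y$, a closed preorder $\le$ on $M$, and a compact set $D\subseteq M$, satisfying the following conditions.

- **(G-1)** The *flow lines* $t\mapsto(\psi_t(y),t)$ are increasing for $\le$.
- **(G-2)** If $a\le b$ and $a\ne b$, then either $t(a)<t(b)$, or $0<t(a)=t(b)<1$ and $a,b\in D$.

For a compact set $V\subseteq M\smallsetminus D$, the *blocking relation* is
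$$R=\{(a,b)\in V\times V:\ a\le c\le b\text{ for some }c\in D\}.$$
It is compact and transitive, and $t(a)<t(b)$ on $R$ by (G-2).

From now on we write $X=X'\sqcup Q\sqcup X''$, where each part is a possibly empty union of components. A link concordance splits accordingly as $F=F'\sqcup G\sqcup F''$.

**Lemma 2.2.2 (Straightening).** *Suppose we have a guide, and a set $V$ as above that contains the image of $G$, such that the following hold.*

- **(S-1)** *$F'$ is level-preserving, and its tracks are increasing for $\le$.*
- **(S-2)** *If $X_i\subseteq Q$ and $j\ne i$, then every segment of a flow line joining $F(X_i\times I)$ to $F(X_j\times I)$ meets $D$.*
- **(S-3)** *$G$ is $R$-bounded.*

*Then $F$ can be deformed to be level-preserving on $X'\sqcup Q$.*

*Proof. Step 1: new height functions.* On $Z=M\sqcup(Q\times I)$, let $\preceq$ be the preorder generated by $\le$, by the track arrows, and by the *mixed relations*
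$$c\preceq z\ \text{ if }\ c\le G(z),\qquad z\preceq c\ \text{ if }\ G(z)\le c\qquad(c\in D,\ z\in Q\times I).$$
A sequence of generating relations that leaves $Q\times I$ at $z$ and next returns at $z'$ yields an $R$-arrow $z\to z'$. By (S-3), $\preceq$ is therefore obtained by boundedly many compositions of closed relations, so it is closed. Also by (S-3), no cycle of generating relations visits both $M$ and $Q\times I$.

By (G-2), and because $G$ misses $D$, a point at the bottom of $Z$ has no predecessor but itself. Likewise a point at the top has no successor but itself. So we may enlarge $\preceq$ by declaring all bottom points least and all top points greatest. In the resulting closed preorder, the mixed relations, the track arrows, and the relations $a\le b$ with $t(a)<t(b)$ are all strict.

Levin's theorem, after rescaling, gives continuous functions $h\colon M\to I$ and $\eta\colon Q\times I\to I$. They equal $0$ at the bottom and $1$ at the top, and have these properties.

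1. $h$ increases strictly along flow lines and along the tracks of $F'$.
2. $\eta(x,s)$ increases strictly with $s$.
3. For $c\in D$, if $c\le G(z)$ then $h(c)<\eta(z)$, and if $G(z)\le c$ then $\eta(z)<h(c)$.

*Step 2: the deformation.* Let $\Phi_s$ move each $a\in M$ along its flow line to the height $(1-s)t(a)+sh(a)$. By (1), this is an isotopy of $M$ rel. ends. Apply it to $F$.

Next slide each point $\Phi_1G(z)$ along its flow line, linearly from the height $h(G(z))$ to the height $\eta(z)$. The segment it sweeps out misses $\Phi_1(D)$. Indeed, if $c\in D$ lies above $G(z)$ on its flow line, then $h(c)$ exceeds both $h(G(z))$ and $\eta(z)$, by (1) and (3). The case of $c$ below $G(z)$ is symmetric. By (S-2), the segment meets neither another component nor a segment swept out by another component. So the slide is a deformation.

The height now increases strictly from $0$ to $1$ along every track of $X'\sqcup Q$. Reparametrising these tracks by height is a further deformation, which makes them level-preserving. ∎

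# Part 3. Straightening beside a link homotopy

In this part we prove the following result and deduce Theorem 1.1.1.

**Proposition 3.0.1 (Adding a Component).** *Let $F$ be level-preserving on $X'$, and let $Q$ be a single component. Suppose that $\dim X'\le n\le N-2$ and $\dim Q\le q$, and that the following hold.*

- **(A-1)** *$q+2n\le3N-6$ or $2n\le N-2$.*
- **(A-2)** *If $X''\neq\emptyset$, then $\dim X''\le N-2$ and $q\le N-2$.*

*Then $F$ can be deformed to be level-preserving on $X'\sqcup Q$.*

Put $d=2n-N+1$ and $e=2N-q-2$. Condition (A-1) says that $d+3\le e$ or $d<0$. Condition (A-2) gives $N\le e$ if $X''\ne\emptyset$.

## 3.1. Elementary moves

Let $f\colon X'\to\operatorname{Int}Y$ be a continuous semialgebraic map. An *elementary move* on $f$ is a homotopy $f+s\lambda v$, $s\in I$, in the coordinates of a cube $C\subseteq\operatorname{Int}Y$. Here $v\in\mathbb R^N$ is nonzero, and $\lambda\colon X'\to\mathbb R$ is continuous, semialgebraic and not identically zero. We require
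$$f(\operatorname{supp}\lambda)\subseteq\operatorname{Int}C,\qquad |v|\max|\lambda|<\rho:=\operatorname{dist}\big(f(\operatorname{supp}\lambda),\partial C\big).$$
These conditions are open in $f$ and $v$.

**Lemma 3.1.1 (Approximation).** *Any homotopy $H_t\colon X'\to\operatorname{Int}Y$ can be uniformly approximated by one that consists of finitely many elementary moves. The moves take place in arbitrarily small cubes, during arbitrarily short disjoint closed intervals in $(0,1)$, and the homotopy is stationary at other times.*

*Proof.* We may assume that $H$ is PL. Fix $t_*\in I$. Choose small cubes $C_i$ and PL functions $\phi_i\colon X'\to I$, for $1\le i\le L$, such that the sets $\phi_i^{-1}(1)$ cover $X'$ and $H_{t_*}(\operatorname{supp}\phi_i)\subseteq\operatorname{Int}C_i$. For $t,t'$ near $t_*$, put
$$g_0=H_t,\qquad g_i=g_{i-1}+\phi_i\cdot(H_{t'}-g_{i-1}),$$
computing in $C_i$. Then $g_L=H_{t'}$. Pass from $g_{i-1}$ to $g_i$ one coordinate at a time, omitting trivial steps. As $t,t'\to t_*$, all these maps converge uniformly to $H_{t_*}$, so the steps become elementary moves. Now take a sufficiently fine subdivision of $I$. ∎

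Given an elementary move, let $\pi\colon C\to\mathbb R^{N-1}$ be the projection along $v$. We call its nonempty fibres *chords*. Let $\Sigma$ be the closure of the set of points of $\pi(C)$ that have at least two preimages under $\pi f\colon f^{-1}(C)\to\pi(C)$. Let $B=\pi^{-1}(\Sigma)$, the union of the *bad chords*. Every bad chord meets $f(X')$. During the move, each point of $X'$ is stationary or stays on one chord.

Call $f$ *generic* if it is finite-to-one and the pairs $x\ne x'$ with $f(x)=f(x')$ form a set of dimension at most $2n-N$. Generic maps are dense by PL general position. Call a semialgebraic set $A\subseteq M\times Y$ *thin for $f$* if
$$\dim A\le e\qquad\text{and}\qquad\dim\big(A\cap(M\times f(X'))\big)\le e-1.$$

**Lemma 3.1.2 (Generic Moves).** *Fix $C$, $\lambda$, a generic map $f$, and a set $A$ that is thin for $f$. For all admissible $v$ outside a nowhere dense set, the following hold.*

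- **(M-1)** *Only finitely many points of $X'$ map into any one chord.*
- **(M-2)** $\dim\Sigma\le d$.
- **(M-3)** *The map $f+\lambda v$ is generic.*
- **(M-4)** $\dim\big(A\cap(M\times B)\big)\le e-1$.

*Proof.* The set $f(X')\cap C$ lies in the zero set of a nonzero polynomial. If the top degree part of this polynomial does not vanish at $v$, then every chord meets $f(X')$ in a finite set. This gives (M-1).

For (M-2), send a pair $(x,x')\in f^{-1}(C)^2$ with $f(x)\ne f(x')$ to the direction of $f(x)-f(x')$ in $\mathbb{RP}^{N-1}$. A generic fibre has dimension at most $2n-(N-1)=d$. The pairs $x\ne x'$ with $f(x)=f(x')$ contribute at most $d-1$.

The map $f+\lambda v$ is finite-to-one by (M-1). Its double pairs with $\lambda(x)=\lambda(x')$ are double pairs of $f$. The others form the fibre over $v$ of the map
$$(x,x')\mapsto\frac{f(x')-f(x)}{\lambda(x)-\lambda(x')}\in\mathbb R^N,$$
which generically has dimension at most $2n-N$. This proves (M-3).

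For (M-4), thinness takes care of the pairs $(a,y)\in A$ with $y\in f(X')$. The triples $(a,y,x)$ with $(a,y)\in A$, $y\in C\smallsetminus f(X')$ and $f(x)\in C$ form a set of dimension at most $e+n$. Send such a triple to the direction of $f(x)-y$. A generic fibre has dimension at most $e+n-(N-1)\le e-1$. Since every bad chord meets $f(X')$, this proves (M-4). ∎

**Lemma 3.1.3 (Isotopy Extension off the Bad Chords).** *For an elementary move there is a semialgebraic isotopy $\theta_s$ of $Y\smallsetminus B$, starting at the identity, that is fixed outside $C$, preserves chords, and satisfies*
$$\theta_s(f(x))=f(x)+s\lambda(x)v\qquad\text{whenever }f(x)\notin B.$$
*For $\varepsilon>0$, let $B^\varepsilon=\{y\in C:\operatorname{dist}(\pi y,\Sigma)\le\varepsilon\}$. There is an isotopy $\theta^\varepsilon_s$ of $Y$ that preserves chords and agrees with $\theta_s$ outside $B^\varepsilon$.*

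*Proof.* Over $\pi(C)\smallsetminus\Sigma$, the map $\pi f$ is proper and injective. So $\lambda$ defines a continuous function on a closed subset of $\pi(C)\smallsetminus\Sigma$. Extend it to a continuous semialgebraic function $\bar\lambda$ on $\pi(C)\smallsetminus\Sigma$, truncated so that $|\bar\lambda|\le\max|\lambda|$. For $y\in C\smallsetminus B$ put
$$\theta_s(y)=y+s\,\min\{1,\operatorname{dist}(y,\partial C)/\rho\}\,\bar\lambda(\pi y)\,v.$$
On each chord the displacement has Lipschitz constant less than $1$ and vanishes at the endpoints. So $\theta_s$ is a homeomorphism, and it has the stated properties. To obtain $\theta_s^\varepsilon$, multiply $\bar\lambda$ by a cut-off function that vanishes near $\Sigma$ and equals $1$ at distance $\varepsilon$ or more from it. ∎

## 3.2. Construction of the guide

We begin the proof of Proposition 3.0.1. Deform $F''$ to be PL and let $E$ be its image, so that $\dim E\le N-1$. Choose a compact polyhedral neighbourhood $V$ of the image of $G$ that misses the images of $F'$ and $F''$.

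By Lemma 3.1.1, we may assume that $F'$ is the trace of elementary moves $(C_j,\lambda_j,v_j)$ from $f_{j-1}$ to $f_j$, for $1\le j\le m$. They take place during disjoint intervals $I_j=[t_j,t_j']$, in increasing order. We may also assume that $f_0$ is generic, and that the image of $F'$ and the sets $C_j\times I_j$ all miss $V\cup E$. These properties survive small changes of the $v_j$, which we make in Section 3.3.

Write $\Sigma_j$, $B_j=B_j^0$ and $B_j^\varepsilon$ for the sets associated with the $j$-th move. Write $\theta_t$ and $\theta_t^\varepsilon$, with $t\in I_j$, for its isotopies. For $\varepsilon\ge0$, set
$$D_\varepsilon=E\cup\bigcup_j\,(B_j^\varepsilon\times I_j).$$
Declare $a\le_\varepsilon b$ if $a$ is joined to $b$ by an *$\varepsilon$-path*, meaning a finite concatenation of segments of the following types.

- (i) Upward vertical segments over the closure of $I\smallsetminus\bigcup I_j$.
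- (ii) Upward segments of curves $t\mapsto(\theta_t(y),t)$, where $t\in I_j$ and $y\notin B_j$.
- (iii) Straight segments, upward or horizontal, in a rectangle $\sigma\times I_j$, where $\sigma$ is a chord in $B^\varepsilon_j$.

The part of this preorder generated within $Y\times I_j$ is closed. Indeed, a limit of pairs joined by segments of type (ii) is either such a pair or lies in a rectangle over a bad chord. The whole preorder is obtained by composing the relations of consecutive slabs, so it is closed too. By compactness, the relations $\le_\varepsilon$ decrease to $\le_0$ as $\varepsilon\to0$.

Define $R_\varepsilon\subseteq V\times V$ from $\le_\varepsilon$ and $D_\varepsilon$ by the formula for the blocking relation. Condition (G-2) holds for all $\varepsilon\ge0$. So the $R_\varepsilon$ are compact, transitive and strictly increase height, and they decrease to $R_0$.

**Lemma 3.2.1.** *For $\varepsilon>0$, let $\psi_t$ be the isotopy that performs the $\theta^\varepsilon_t$ in succession and is stationary between the $I_j$. Then $(\psi_t,\le_\varepsilon,D_\varepsilon)$ is a guide. It satisfies (S-1), and it satisfies (S-2) for any $G$ with image in $V$.*

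*Proof.* During $I_j$, a flow line or a track of $F'$ is either of type (ii) or stays in one rectangle as in (iii). Between the $I_j$, both are vertical. This gives (G-1) and (S-1).

Outside $D_\varepsilon$, the tracks of $F'$ follow flow lines, by Lemma 3.1.3. So a flow segment that misses $D_\varepsilon$ and meets a track of $F'$ is contained in that track, and cannot reach $V$. A segment that reaches the image of $F''$ meets $E\subseteq D_\varepsilon$. This gives (S-2). ∎

## 3.3. The dimension of the blocking relation

**Lemma 3.3.1.** *After arbitrarily small changes of the $v_j$, the relation $R_0$ lies in a semialgebraic set of dimension at most $e+1=2N-q-1$.*

*Proof.* Put $t_0=t_0'=0$ and $t_{m+1}=\infty$. Let $A_j$ be the set of $(a,y)\in V\times Y$ such that
$$a\le_0c\le_0(y,t)\qquad\text{for some }c\in D_0\text{ and some }t\in I\text{ with }t_j'\le t<t_{j+1}.$$
It is semialgebraic and depends only on the first $j$ moves. We arrange inductively that $f_j$ is generic and that $A_j$ is thin for $f_j$. For $j\ge1$, choose $v_j$ by Lemma 3.1.2, applied to $f_{j-1}$ and $A_{j-1}$.

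Given $(a,y)\in A_j$, take a $0$-path from $a$ to $(y,t)$ that meets $D_0$. Let $c$ be its first point in $D_0$. Before $c$, the path uses only segments of types (i) and (ii), so $a$ is determined by $c$ and $t(a)$. There are three cases, of which only the first occurs for $j=0$. We check that each contributes a thin set.

*Case 1: $c\in E$ and $t(c)\ge t_j$.* Since $E$ misses $C_j\times I_j$, the path is vertical from $c$ onwards. So $y$ is the projection of $c$, and $y\notin f_j(X')$ because $E$ misses the image of $F'$. These pairs form a set of dimension at most $\dim E+1\le N\le e$. There are none if $X''=\emptyset$.

*Case 2: $c\in B_j\times I_j$.* Then $t(c)=t_j$, and $y$ lies on the chord of $c$. The pair $(a,y)$ is determined by a point of $\Sigma_j$, two points of its chord, and $t(a)$. By (M-2) this gives dimension at most $d+3\le e$, and there are no such pairs if $d<0$. By (M-1), the condition $y\in f_j(X')$ lowers the bound by one.

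*Case 3: $t(c)<t_j$.* Just below the height $t_j$, the path lies over a point $y_0$ with $(a,y_0)\in A_{j-1}$.

If $y_0\notin B_j$, then $y=\theta_{t_j'}(y_0)$. The bijection $\theta_{t'_j}$ carries $f_{j-1}(X')\smallsetminus B_j$ onto $f_j(X')\smallsetminus B_j$, so it preserves thinness.

If $y_0\in B_j$, then $y$ lies on the chord of $y_0$. By (M-4), the pairs $(a,y_0)$ form a set of dimension at most $e-1$. So the pairs $(a,y)$ form a set of dimension at most $e$. By (M-1), those with $y\in f_j(X')$ form a set of dimension at most $e-1$.

This completes the induction. Finally, let $(a,b)\in R_0$, where $b=(y,t)$ and $t_j\le t<t_{j+1}$. If $t\in I_j$, then $y\notin C_j$ and so $b\le_0(y,t_j')$. In either case $(a,y)\in A_j$. Hence $R_0\subseteq\bigcup_j A_j\times I$. ∎

*Proof of Proposition 3.0.1.* By Lemmas 3.3.1 and 2.1.2, we may perturb $G$ inside $V$ so that, for some $\ell$, no directed path has $\ell$ $R_0$-arrows.

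For $\varepsilon\geq0$, consider the tuples $(z_1,z_1',\dots,z_\ell,z_\ell')$ with $R_\varepsilon$-arrows $z_i\to z_i'$, and with $z_{i+1}$ equal to or later than $z_i'$ on the same track. They form a compact set. As $\varepsilon\to0$, these sets decrease to the corresponding set for $R_0$, which is empty. So $G$ is $R_\varepsilon$-bounded for some $\varepsilon>0$. Now apply Lemmas 3.2.1 and 2.2.2. ∎

## 3.4. Proof of Theorem 1.1.1

If $n_1\le N-2$, apply Proposition 3.0.1 to one component after another, with $n=q=N-2$.

If $n_1\ge N-1$, then either hypothesis gives $n_2\le N-3$. We first straighten $Q=X_2\sqcup\dots\sqcup X_r$, with $X'=\emptyset$. Choose disjoint open neighbourhoods $W_i$ of the sets $F(X_i\times I)$, for $i\ge2$, that miss $F(X_1\times I)$. Use the constant isotopy, the order along vertical lines, and $D=M\smallsetminus\bigcup W_i$. Let $V\subseteq\bigcup W_i$ be a compact neighbourhood of the image of $G$.

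Condition (S-2) holds and survives small perturbations of $G$. The blocking relation consists of pairs on a common vertical line, and such pairs form a set of dimension $N+2\le2N-n_2-1$. By Lemmas 2.1.2 and 2.2.2, we can deform $F$ to be level-preserving on $X_2\sqcup\dots\sqcup X_r$.

Now apply Proposition 3.0.1 with $X'=X_2\sqcup\dots\sqcup X_r$, $Q=X_1$, $X''=\emptyset$, $n=n_2$ and $q=n_1$. ∎

# Part 4. Examples and applications

Let $n$, $q$ and $Y$ be as in Theorem 1.1.2. Put $k=N-n\ge2$ and $d=2n-N+1\ge0$. We write link maps as pairs $(g,f)$, with $g$ defined on $S^q$ and $f$ on $S^n$.

## 4.1. The finger move

We use the finger move, whose higher dimensional form appears in [BPT]. Take an unknotted $n$-sphere in $Y$ and an embedded arc that meets it precisely in its endpoints. A neighbourhood of the arc has coordinates
$$(u,u',w,z)\in\mathbb R^{k-1}\times\mathbb R^{k-1}\times\mathbb R^d\times\mathbb R$$
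in which the sphere consists of the two sheets $\{u=0,\ z=0\}$ and $\{u'=0,\ z=1\}$. Choose a smooth nondecreasing function $\varphi$ with $\varphi(s)=s-1$ for $s\le7/4$ and $\varphi(s)=1$ for $s\ge3$. The finger move is the linear homotopy of the second sheet to
$$\{u'=0,\ z=\varphi(|u|^2+|w|^2)\}.$$

If $d\ge1$, the sheets now meet transversely in a $(d-1)$-sphere. The boundary of the *Whitney ball* $\Omega=\{u=u'=0,\ |w|^2-1\le z\le0\}$ consists of a $d$-disc in each sheet. If $d=0$, the trace of the move has a single transverse double point. Near a transverse double point, the complement retracts to the *Clifford torus* $S^{k-1}\times S^{k-1}$, whose factors are meridians of the two sheets.

In both examples below, $g$ is a Whitehead product $[\gamma,\sigma]$, where $\gamma$ dies in the complement of the trace of finger moves. Then $g$ dies there too. As this complement is connected, $(g,f)$ is link concordant to a link map that is constant on $S^q$. The other component can then be contracted in the complement of that point. So in each case it remains to show that $(g,f)$ is not link homotopic to a link map that is constant on $S^q$.

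## 4.2. The case $2n\ge N$

Here $n\ge2$, $1\le d\le n-1$ and $q\ge N-1$. Homology and cohomology have coefficients in $\mathbb Z/2$.

Let $(g,f)$ be any link map $S^q\sqcup S^n\to S^N$. Choose a compact connected codimension zero submanifold $U$ that contains $f(S^n)$ in its interior and misses $g(S^q)$. Write $U^c=S^N\smallsetminus U$. We define two linear maps.

**The map $\kappa\colon H_d(U)\to H^1(U)$.** Alexander duality gives
$$H_1(U)\cong H^{N-2}(U^c),\qquad H_d(U)\cong H^{2k-2}(U^c),\qquad H^j(U^c)=0\ \text{ for }j\ge N-1.$$
So the mapping cone $U^c\cup_ge^{q+1}$ has $H^{q+1}=\mathbb Z/2$, and it has the cohomology of $U^c$ in degrees up to $N-2$. Since $(N-2)+(2k-2)=q+1$, its cup product is a pairing $H_1(U)\times H_d(U)\to\mathbb Z/2$. Let $\kappa$ be the adjoint. It depends only on the homotopy class of $g$ in $U^c$, and it vanishes if $g$ is constant.

**The map $\tau\colon H^1(U)\to H_d(U)$.** This is a double point invariant in the spirit of Hatcher and Quinn [HQ] and Kirk [Ki]. Perturb $f$ to be smooth, with $f\times f$ transverse to the diagonal at pairs of distinct points. A pair $x\ne x'$ with $f(x)=f(x')$ determines a *double point loop*, the image of a path from $x$ to $x'$.

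For $\alpha\in H^1(U)$, let $\Delta_\alpha$ be the set of pairs on whose loop $\alpha$ is nonzero. It stays away from the diagonal, where the loops are small. So it is a closed $(d-1)$-manifold with a free involution. The mapping cylinder of $\Delta_\alpha\to\Delta_\alpha/(\mathbb Z/2)$ is a compact $d$-manifold. It maps to $U$, and its boundary maps compatibly to $S^n$ by the first coordinate. This gives a class $\tau(\alpha)$ in the relative group $H_d(f)$ of $f\colon S^n\to U$. That group equals $H_d(U)$, because $1\le d<n$.

The map $\tau$ is linear, since $\Delta_{\alpha+\beta}$ is the symmetric difference of $\Delta_\alpha$ and $\Delta_\beta$. A generic homotopy of $f$ in $U$ gives a cobordism of all these data. So $\tau$ depends only on the homotopy class of $f$ in $U$.

**Lemma 4.2.1.** *Whether the endomorphism $\kappa\tau$ of $H^1(U)$ is nilpotent depends only on the link homotopy class of $(g,f)$.*

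*Proof.* For an inclusion $i\colon U\to U'$ of two choices, naturality gives $\kappa=i^*\kappa'i_*$ and $\tau'=i_*\tau i^*$. With $P=\kappa'i_*\tau$, we get $\kappa\tau=i^*P$ and $\kappa'\tau'=Pi^*$. One of these is nilpotent if and only if the other is. Any two choices contain a third, so nilpotence is independent of $U$. For fixed $U$, the maps $\kappa$ and $\tau$ do not change under small changes of $(g,f)$. ∎

*Proof of Theorem 1.1.2 for $2n\ge N$.* Let $f$ be obtained from the unknot by two finger moves along disjoint arcs. Let $U$ be a regular neighbourhood of its image.

Let $\gamma\in\pi_{N-2}(U^c)$ be represented by the sphere $\{z=\tfrac12,\ |u|^2+|u'|^2+|w|^2=4\}$ in the coordinates of the first finger. This sphere is untouched by the moves. Before they are performed, it bounds a disc in $\{z=\tfrac12\}$ that misses the unknot. So $\gamma$ dies in the complement of the trace of the homotopy that undoes the moves.

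Let $T_1$ and $T_2$ be Clifford tori at double points of the first and second finger. The group $\pi_1(U^c)$ is trivial if $k\ge3$. It is cyclic if $k=2$, since a finger move only adds relations to the fundamental group of the complement. So all meridians represent the same element of $\pi_{k-1}(U^c)$, up to sign. After reflections and a homotopy, $T_1$ and $T_2$ therefore agree on $S^{k-1}\vee S^{k-1}$. Their difference is a class $\sigma\in\pi_{2k-2}(U^c)$ with Hurewicz image $[T_1]+[T_2]$. Put
$$g=[\gamma,\sigma]\in\pi_q(U^c).$$

Linking with $\gamma$ and $\sigma$ defines classes $\bar\gamma\in H^1(U)$ and $\bar\sigma\in H^d(U)$. The mapping cone of $g$ receives a map from $S^{N-2}\times S^{2k-2}$ that has degree one on the top cell. Hence
$$\kappa(\xi)=\bar\sigma(\xi)\,\bar\gamma+\bar\gamma(\xi)\,\bar\sigma,$$
where the second term is present only if $d=1$.

The disc bounded by $\gamma$ meets $f(S^n)$ transversely, in a sphere that cuts off the tip of the first finger. So $\bar\gamma$ is nonzero precisely on the double point loops of the first finger. In particular $\bar\gamma\ne0$, and $\tau(\bar\gamma)=[\partial\Omega]$, where $\Omega$ is the Whitney ball of that finger.

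The ball $\Omega$ meets $T_1$ transversely in one point, and it misses $T_2$ and $\gamma$. Thus $\bar\sigma[\partial\Omega]=1$, and $\bar\gamma[\partial\Omega]=0$ if $d=1$. We conclude that $\kappa\tau(\bar\gamma)=\bar\gamma$, so $\kappa\tau$ is not nilpotent. Since $\kappa=0$ for a link map that is constant on $S^q$, Lemma 4.2.1 completes the proof. ∎

## 4.3. The case $2n=N-1$

Here $d=0$ and $q=4n-2$. We identify the universal cover of $Y=S^1\times S^{2n}$ with the complement of two points in $S^N$.

*Proof of Theorem 1.1.2 for $2n=N-1$.* Let $f$ be an unknot in a ball that misses $\{\mathrm{pt}\}\times S^{2n}$. Consider a finger move along an arc that runs once around $S^1$. In a lift of its coordinate neighbourhood, the two sheets belong to different lifts $K_0$ and $K_1$ of the unknot. These are separated by a lift $\sigma$ of $\{\mathrm{pt}\}\times S^{2n}$.

Let $\mu_0,\mu_1$ be meridians of the two sheets, based in the coordinate neighbourhood. In the complement of all lifts of the unknot, put
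$$\gamma=[\mu_0,\mu_1],\qquad\tilde g=[\gamma,\sigma].$$
Let $g$ be the projection of $\tilde g$ to $Y$. The Clifford torus shows that the projection of $\gamma$ dies in the complement of the trace of the finger move.

Suppose there is a link homotopy from $(g,f)$ to a link map that is constant on $S^q$. Lift it to a motion of $\tilde g$, $K_0$ and $K_1$. Stop just before $K_0$ and $K_1$ first meet, or run to the end if they never do. In either case we obtain a three-component link homotopy in $S^N$, at the end of which an arc joins $K_0$ to $K_1$ in the complement of the third component. After a perturbation, $K_0\sqcup K_1$ moves by an isotopy, except for finitely many self-crossings of the components. We may take the arc to be embedded and to meet $K_0\sqcup K_1$ only in its endpoints.

Let $W\subseteq S^N\times I$ be the complement of the trace of $K_0\sqcup K_1$. Its bottom is
$$W_0\simeq S^n\vee S^n\vee S^{2n},$$
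with summands given by $\mu_0$, $\mu_1$ and $\sigma$. Each crossing glues in a Clifford torus along its two factors. So up to homotopy, $W$ arises from $W_0$ by attaching $2n$-cells, each along a Whitehead product of two meridians of the same component. Let $W'$ be the complement of $K_0$, $K_1$ and the arc in the top level. Then $\tilde g$ is homotopic in $W$ to a map into $W'$.

Suppose $n=1$. Then $W'$ is the complement of a connected graph in $S^3$, so $\pi_2(W')=0$ by the sphere theorem. Hence $\tilde g=0$ in $\pi_2(W)$. On the other hand, $W$ is homotopy equivalent to the wedge of a 2-complex with $\sigma$, so $\sigma$ generates a free $\mathbb Z[\pi_1W]$-submodule of $\pi_2(W)$. Since $\tilde g=\pm(\gamma-1)\sigma$, we get $\gamma=1$ in $\pi_1(W)$. But $\pi_1(W)$ maps onto the free class two nilpotent group on $\mu_0,\mu_1$, because any two conjugates of a generator commute there. The image of $\gamma$ is nontrivial, a contradiction.

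Suppose $n\ge2$. Let $Z=K(\mathbb Z,n)\vee K(\mathbb Z,n)$. The inclusion $W_0\to Z\vee S^{2n}$ kills $[\mu_0,\mu_0]$ and $[\mu_1,\mu_1]$, so it extends to a map $\phi$ on $W$. The space $W'$ is simply connected, so Alexander duality gives $W'\simeq S^n\vee S^n$. Therefore $\phi|_{W'}$ deforms into $Z$, and $\phi\tilde g$ comes from $\pi_q(Z)$. The retraction onto $Z$ kills $\phi\tilde g$, so $\phi\tilde g=0$.

However, the rational homotopy Lie algebra of a wedge of simply connected spaces of finite type is the free product of those of the summands [FHT, Section 24]. In this free product $[[\mu_0,\mu_1],\sigma]\ne0$, since the word $\mu_0\mu_1\sigma$ occurs with coefficient $\pm1$ in the enveloping algebra. This is again a contradiction. ∎

## 4.4. Proof of Corollary 1.1.3

Sufficiency is Theorem 1.1.1. Suppose both inequalities fail. Put $n=\min(n_2,N-2)$ and $q=3N-5-2n$. Then $2n\ge N-1$ and $q\le n_1$, so Theorem 1.1.2 applies.

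Let $X_1=S^q\times S^{n_1-q}$ and $X_2=S^n\times S^{n_2-n}$, omitting any factor $S^0$. Precompose with the projections the concordance constructed above, from $(g,f)$ to a link map that is constant on $S^q$. Take any closed connected manifolds of the right dimensions for the remaining components. Map them constantly to distinct points just off the unknot, near a point of it that stays fixed during the finger moves.

This gives a link concordance. A link homotopy between its ends would restrict to one on $S^q\sqcup S^n$, which we have shown to be impossible. ∎
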